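\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\om}{\omega}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\La}{\Lambda}
\newcommand{\De}{\Delta}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sh}{\mathbb S}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ver}{\mathrm{Vert}}
\newcommand{\bla}{\bigl\langle}
\newcommand{\bra}{\bigr\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Hamiltonian $S^1$-manifolds are strongly uniruled}
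\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed Hamiltonian $S^1$-manifold has a nonzero two-point Gromov--Witten invariant with a point constraint, in a class whose area is at most the oscillation of the moment map. Such a manifold is therefore strongly uniruled, which answers a question of McDuff. The proof uses the equivariant form of the Seidel map. We also show that McDuff's uniruledness theorem for Hamiltonian loops with a fixed maximum is false as stated. In dimension at least four, nonconstant loops of this kind exist exactly when some sphere has positive area and positive Chern number. Even a Hofer length minimizing loop does not force a manifold to be uniruled.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A projective variety is uniruled if it is covered by rational curves. In symplectic geometry this condition is expressed through genus zero Gromov--Witten invariants. Let $(M,\om)$ be a closed connected symplectic manifold of dimension $2n>0$, and let $pt\in H^{2n}(M)$ be the Poincar\'e dual of a point. One says that $M$ is {\bf uniruled} if some invariant $\bla pt,a_2,\dots,a_k\bra^M_\be$ with $\be\ne0$ is nonzero, and {\bf strongly uniruled} if this happens with $k\le 3$. The first property is preserved by blowing up and down, by Hu--Li--Ruan~\cite{HLR}. The second is the one that can be read off from the small quantum cohomology ring. For projective manifolds the two agree, by work of Koll\'ar and Ruan; see \cite[\S4]{HLR}.

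McDuff's paper \cite{Mc09} asserts that every manifold with a nontrivial Hamiltonian circle action is uniruled, and leaves open whether it is strongly uniruled. The stronger conclusion is derived in \cite[\S4]{Mc09} for semifree actions, for certain actions with isotropy of order at most two, and when $H^2(M)$ generates the cohomology ring. More recently Bai--Shelukhin--Wilkins--Xu~\cite{BSWX} have shown that a nontrivial Hamiltonian diffeomorphism of finite order already forces $M$ to be covered by $J$-holomorphic spheres. Their argument uses quantum Steenrod operations and does not produce a nonzero rational Gromov--Witten invariant.

Our main result settles the question for all circle actions. It needs only two insertions, and it bounds the area of the class.

\begin{thm}\label{thm:main}
Suppose that $(M,\om)$ has a nontrivial Hamiltonian circle action with moment map $K$. Then there are $\be\in H_2(M;\Z)$ and $a\in H^{ev}(M;\Q)$ such that
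$$
\bla pt,a\bra^M_\be\ne0,\qquad 0<\om(\be)\le \max K-\min K .
$$
In particular, $(M,\om)$ is strongly uniruled.
\end{thm}

Both bounds are sharp. If $n\ge2$, all invariants $\bla pt\bra_\be$ of $\PP^n$ vanish for dimensional reasons. For the action on $\PP^n$ that rotates one homogeneous coordinate, $\max K-\min K$ is the area of a line.

The {\bf lattice width} of the moment polytope of an effective Hamiltonian torus action is the infimum of $\max K-\min K$ over the moment maps $K$ of the circle subgroups.

\begin{cor}\label{cor:width}
If a torus of positive dimension acts on $(M,\om)$ effectively and in a Hamiltonian way, then the Gromov width of $M$ is at most the lattice width of the moment polytope.
\end{cor}

For toric manifolds this inequality was proposed by Averkov--Hofscheier--Nill~\cite{AHN}; see Bonala--Cupit-Foutou~\cite{BC} for that case.

Like the argument in \cite{Mc09}, our proof starts from the Seidel element of the action, which counts sections of an $M$-bundle $P\to S^2$. However, we do not blow up. We use instead the fact that the rotation of $S^2$ lifts to $P$, acting trivially on one of the two fixed fibers. Counting sections equivariantly gives a {\bf shift operator}, which carries solutions of the equivariant quantum differential equation to solutions of the ordinary one. A point at the maximum of $K$ determines a solution of the first equation. If the invariants in Theorem~\ref{thm:main} all vanished, its image would be divisible by the equivariant parameter in a range of areas large enough to contradict the invertibility of the Seidel element.

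Shift operators and their compatibility with the quantum differential equation come from algebraic geometry: see Okounkov--Pandharipande~\cite{OP}, Braverman--Maulik--Okounkov~\cite{BMO} and Iritani~\cite{Ir}. Symplectic versions, under monotonicity assumptions, are due to Liebenschutz-Jones~\cite{LJ} and Gonz\'alez--Mak--Pomerleano~\cite{GMP}.

This proof needs a circle action on all of $M$, whereas the main theorem of \cite{Mc09} is stated for more general loops. Let $\ga=\{\phi_t\}$ be a loop in $\Ham(M,\om)$ generated by $K_t$. A point $x_0$ is a {\bf fixed maximum} of $\ga$ if $K_t(x)\le K_t(x_0)$ for all $x$ and $t$. It is {\bf strict} if equality holds only for $x=x_0$. The loop is an {\bf effective circle action near} $x_0$ if, in Darboux coordinates centered there, $K_t=K_t(x_0)-\pi\sum m_j|\zeta_j|^2$ for positive integers $m_j$ with greatest common divisor $1$. According to \cite[Thm~1.1]{Mc09}, a loop with all these properties can exist only if $M$ is uniruled. Using that statement, Chance~\cite{Ch} (in dimension four) and Wang--Zhou~\cite[Thms~B, C]{WZ} (in general) drew the same conclusion for every nonconstant loop with a fixed maximum, and for every noncontractible loop that minimizes Hofer length in its homotopy class.

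These statements about loops do not hold. The existence of a loop with a fixed maximum is in fact a topological condition.

\begin{thm}\label{thm:loop}
If $\dim M\ge4$, the following are equivalent.
\begin{enumerate}
\item[(i)] $\Ham(M,\om)$ contains a nonconstant loop with a fixed maximum.
\item[(ii)] $\Ham(M,\om)$ contains a contractible loop with a strict fixed maximum near which it is an effective circle action.
\item[(iii)] There is $\be\in\pi_2(M)$ with $\om(\be)>0$ and $c_1(\be)>0$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:ex}
Let $n\ge2$.
\begin{enumerate}
\item[(i)] The K\"ahler blow up of an $n$-dimensional complex torus at one point is not uniruled, but has a loop as in Theorem~\ref{thm:loop}(ii).
\item[(ii)] There is a closed symplectic $2n$-manifold that is not uniruled and has a noncontractible Hamiltonian loop of minimal Hofer length in its homotopy class.
\end{enumerate}
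\end{cor}

In \cite{Mc09} the statement about circle actions is deduced from the one about loops. Thus Theorem~\ref{thm:main} also supplies a proof of the former. In Remark~\ref{rmk:gap} we indicate where the earlier argument appears to break down.

\begin{rmk}
(i) Condition (iii) of Theorem~\ref{thm:loop} also occurs in Ginzburg--G\"urel~\cite{GG}, as a necessary condition for the existence of a Hamiltonian diffeomorphism with finitely many periodic points.

(ii) We do not decide whether a nontrivial Hamiltonian diffeomorphism of finite order forces $M$ to be uniruled; cf.\ \cite{BSWX}. Our equivariant parameter has no rational counterpart for a finite group. Nor do we decide whether every uniruled manifold is strongly uniruled.
\end{rmk}

Theorem~\ref{thm:main} is proved in \S\ref{s:main}, using properties of the shift operator that are established in \S\ref{s:GW}. The results on loops are in \S\ref{s:loop}.

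\begin{rmk}[Foundations]\label{rmk:tech}
We quote two results from Gromov--Witten theory. The first is the existence of equivariant invariants of closed Hamiltonian manifolds that satisfy the Kontsevich--Manin axioms and the virtual localization formula. In this generality it is due to Hirschi~\cite{Hi}, who uses the global Kuranishi charts of \cite{HS}. The second is the invertibility of the Seidel element \cite{Se,LMP}, proved for all closed $M$ in \cite{Mc00}; see \cite{AMS,BPX} for the underlying degeneration argument in the setting of global charts. Precise statements are in \S\ref{s:GW} and \S\ref{ss:S} respectively. The construction of the loops in Corollary~\ref{cor:ex} uses no holomorphic curve theory.
\end{rmk}

\section{The main argument}\label{s:main}

We first recall the bundle $P\to S^2$ and the Seidel element. We then state the properties of the shift operator and study its inverse. Theorem~\ref{thm:main} follows by applying the operator to one particular formal series.

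Cohomology has real coefficients, and $(\cdot,\cdot)$ denotes the Poincar\'e pairing. For a domain $R$, let $\La_R$ be the ring of series $c=\sum_{d\in\R}c_dT^d$, $c_d\in R$, that have only finitely many nonzero terms with $d$ below any given bound. Such a series is a unit if its lowest coefficient is a unit. We use the same notation $c_d$ for the coefficients of series of vectors or operators, and we put $\p:=T\frac{d}{dT}$. In the small quantum product $*$ on $H^{ev}(M)\otimes\La_\R$, the class $\be$ has weight $T^{\om(\be)}$. Hamiltonian vector fields are defined by $\iota_{X_K}\om=-dK$, so that $\pi|\zeta|^2$ generates $\zeta\mapsto e^{2\pi it}\zeta$.

\subsection{The Seidel element}\label{ss:S}

The material here is standard; cf.\ \cite[\S2.2]{Mc09} and \cite[Ch.~8, 11]{MS}. Let $\ga=\{\phi_t\}_{t\in\R/\Z}$ be a smooth loop in $\Ham(M,\om)$ based at the identity. Choose a generating Hamiltonian with $K_t\le0$, and put
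$$
F:=\{x\in M: K_t(x)=0\text{ for all }t\}.
$$
If $\ga$ has a fixed maximum, we normalize so that $\max K_t=0$. Then $F$ is the set of fixed maxima.

Write $S^2=\C\cup\{\infty\}$ with coordinate $re^{2\pi it}$, and let $D_0=\{r\le1\}$, $D_\infty=\{r\ge1\}$. Define $\pi:P\to S^2$ by
$$
P:=(M\times D_0)\cup(M\times D_\infty),\qquad (\phi_t(x),e^{2\pi it})_0\sim(x,e^{2\pi it})_\infty .
$$
Let $\rho:[0,1]\to[0,1]$ be smooth and nondecreasing, equal to $0$ near $0$ and to $1$ near $1$. The formulas
$$
\tau=\om-d\bigl(\rho(r)K_t\,dt\bigr)\ \text{ over }D_0,\qquad \tau=\om\ \text{ over }D_\infty
$$
define a closed $2$-form on $P$. Call a vector horizontal if it is $\tau$-orthogonal to the fiber. Over $D_0$ the horizontal plane is spanned by $\p_r$ and $\p_t+\rho X_{K_t}$, and $\tau$ takes the value $-\rho'K_t\ge0$ on this pair. Over $D_\infty$ it vanishes on the horizontal plane. Put $h:=r^2/(1+r^2)$ and $\nu:=dh\wedge dt$. Then $\Omega:=\tau+\pi^*\nu$ is symplectic.

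We use almost complex structures $J$ on $P$ that preserve the vertical and horizontal spaces, are compatible with $\om$ on the fibers, and make $\pi$ holomorphic. They are compatible with $\Omega$. A class in $H_2(P;\Z)$ is a {\bf fiber class} or a {\bf section class} if its degree over $S^2$ is $0$ or $1$, respectively. Each $x\in F$ is fixed by $\ga$, and so gives a constant section $s_x$, with $\tau(s_x)=0$. The vertical Chern number $c_1^\Ver(s_x)$ is the degree of the loop $d\phi_t(x)$ in $\pi_1(\mathrm{Sp}(2n))=\Z$.

\begin{lemma}\label{le:min}
If a $J$-holomorphic stable map represents a section class $\si$, then $\tau(\si)\ge0$. If equality holds, its image is $s_x$ for some $x\in F$.
\end{lemma}

\begin{proof}
We have $\tau(v,Jv)\ge0$ for every tangent vector $v$, with strict inequality unless $v$ is horizontal. This gives the first claim. If $\tau(\si)=0$, there are no nonconstant components in the fibers, and the remaining component is a horizontal section along which $\rho'K_t=0$. Over $D_0$ such a section is constant on rays, and hence has a constant value $x$. Then $K_t(x)=0$ for all $t$, and the section is $s_x$.
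\end{proof}

Let $i:M\to P$ be the inclusion of a fiber. The {\bf Seidel element} $\Ss(\ga)\in H^{ev}(M)\otimes\La_\R$ is defined by
$$
(\Ss(\ga),a)=\sum_\si\bla i_*a\bra^P_\si\,T^{\tau(\si)},
$$
where $\si$ runs over the section classes. This differs from the usual normalization by a power of $T$. By \cite{Se,LMP,Mc00}, {\it $\Ss(\ga)$ is a unit for the quantum product}, and
\begin{equation}\label{eq:S}
(\Ss(\ga)*b,a)=\sum_\si\bla i_*b,i_*a\bra^P_\si\,T^{\tau(\si)} .
\end{equation}

\subsection{The shift operator and its inverse}\label{ss:shift}

From now until the end of \S\ref{s:GW}, $\ga$ is a nontrivial circle action. Its moment map $K$ has image $[-\De,0]$, where $\De:=\max K-\min K$, and $F$ is the maximal fixed component. Choose $p\in F$. The weights of the action at $p$ are nonpositive and not all zero, so that
$$
m:=-c_1^\Ver(s_p)\ge1 .
$$

Write $H^*_{S^1}(\text{point})=\R[z]$. We fix the sign of $z$ by using the Cartan differential $d+z\iota_X$. Thus a closed invariant $2$-form $\alpha$ with $\iota_X\alpha=-d\mu$ extends to the equivariant class $[\alpha+z\mu]$. Put
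$$
V_0:=H^{ev}(M)[z],\qquad V_\infty:=H^{ev}_{S^1}(M),
$$
where in the second module $\theta\in S^1$ acts by $\phi_{-\theta}$. Since Hamiltonian actions are equivariantly formal, both are free $\R[z]$-modules that reduce to $H^{ev}(M)$ at $z=0$. The module $V_\infty$ contains $\hat\om:=[\om-zK]$ and the equivariant Poincar\'e dual $[p]$ of $p$. Because $K(p)=0$,
\begin{equation}\label{eq:p}
\hat\om\cup[p]=0,\qquad [p]\big|_{z=0}=pt .
\end{equation}
By the Atiyah--Bott localization theorem, $V_\infty\otimes\R(z)$ is the sum of the spaces $H^{ev}(F')\otimes\R(z)$ over the fixed components $F'$. On each summand $\hat\om$ acts as $-zK(F')$ plus a nilpotent operator. Hence
\begin{equation}\label{eq:inv}
zd+\hat\om\ \text{ is invertible on }V_\infty\otimes\R(z)\text{ for every real }d\notin[-\De,0].
\end{equation}

Let $A=\sum_{d\ge0}A_dT^d$ be quantum multiplication by $[\om]$, extended $\R[z]$-linearly to $V_0$. Thus $A_0$ is cup product with $[\om]$, and the divisor axiom gives
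\begin{equation}\label{eq:A}
(A_db,a)=d\sum_{\om(\be)=d}\bla b,a\bra^M_\be,\qquad d>0 .
\end{equation}

The following proposition is proved in \S\ref{s:GW}.

\begin{prop}\label{prop:shift}
There are series $\Sh=\sum_{d\ge0}\Sh_dT^d$ and $B=\sum_{d\ge0}B_dT^d$ of $\R[z]$-linear maps $\Sh_d:V_\infty\to V_0$ and $B_d:V_\infty\to V_\infty$ with the following properties.
\begin{enumerate}
\item[(i)] At $z=0$, the operator $\Sh$ is quantum multiplication by $\Ss(\ga)$.
\item[(ii)] $B_0$ is cup product with $\hat\om$, and
\begin{equation}\label{eq:int}
z\,\p\Sh+A\,\Sh=\Sh B .
\end{equation}
\item[(iii)] $\Sh_0[p]=c\,z^m\,pt$ for some $c\in\R$.
\end{enumerate}
\end{prop}

The differential equation \eqref{eq:int} controls the inverse of $\Sh$ in both variables $z$ and $T$. Let $R\subset\R(z)$ be the ring of rational functions with no pole at $z=0$.

\begin{lemma}\label{le:U}
The operator $\Sh$ has an inverse of the form $U=\sum_{d\ge-\De}U_dT^d$, where each $U_d$ maps $V_0$ to $V_\infty\otimes R$.
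\end{lemma}

\begin{proof}
Choose $\R[z]$-bases of $V_0$ and $V_\infty$, and let $D:=\det\Sh\in\La_{\R[z]}$. Since $\Ss(\ga)$ is a unit, $D|_{z=0}\ne0$. By \eqref{eq:int} and the formula for the derivative of a determinant,
$$
z\,\p D=(\tr B-\tr A)\,D .
$$
Setting $z=0$, we see that $\tr B-\tr A=zg$ for some $g=\sum_{d\ge0}g_dT^d\in\La_{\R[z]}$. Thus $\p D=gD$. If $D_eT^e$ is the lowest term of $D$, then $g_0=e$ and
$$
(d-e)D_d=\sum_{d'>0}g_{d'}D_{d-d'},\qquad d>e .
$$
By induction on $d$, the polynomial $D_e$ divides every $D_d$. Since $D|_{z=0}\ne0$, it follows that $D_e(0)\ne0$. Therefore $D$ is a unit in $\La_R$, and $\Sh$ has an inverse $U$ with entries in $\La_R$.

Equation \eqref{eq:int} gives $z\,\p U+BU=UA$. If $U_kT^k$ is the lowest term of $U$, then $(zk+\hat\om)U_k=U_kA_0$. As $A_0^{n+1}=0$, this implies $(zk+\hat\om)^{n+1}U_k=0$. Hence $k\ge-\De$ by \eqref{eq:inv}.
\end{proof}

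\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first solve the equation $z\,\p v+Bv=0$ by a series
$$
v=[p]+\sum_{d>0}v_dT^d,\qquad v_d\in V_\infty\otimes\R(z).
$$
Here $d$ runs over the additive monoid generated by the exponents of $B$, which has finitely many elements below any bound. The constant term of the equation holds by \eqref{eq:p}. The other terms read
$$
(zd+\hat\om)v_d=-\sum_{0<d'\le d}B_{d'}v_{d-d'},
$$
and by \eqref{eq:inv} they can be solved recursively.

Now put $w:=\Sh v=\sum_{d\ge0}w_dT^d$. By Proposition~\ref{prop:shift},
\begin{equation}\label{eq:w}
z\,\p w+Aw=0,\qquad w_0=c\,z^m\,pt .
\end{equation}
We claim that $w_d\ne0$ for some $d\in(0,\De]$. By Lemma~\ref{le:U}, the constant term of the identity $v=Uw$ is
$$
[p]=\sum_{0\le d\le\De}U_{-d}\,w_d .
$$
If the claim were false, we would have $[p]=c\,z^m\,U_0(pt)$. Since $m\ge1$ and $U_0$ has no pole at $z=0$, the right side vanishes at $z=0$. This contradicts \eqref{eq:p}.

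Let $d\in(0,\De]$ be the least positive number with $w_d\ne0$. The coefficient of $T^d$ in \eqref{eq:w} gives
$$
(zd+A_0)w_d=-c\,z^mA_d(pt).
$$
The left side is nonzero because $A_0$ is nilpotent. Hence $A_d(pt)\ne0$. By \eqref{eq:A} there are a class $\be$ of area $d$ and an even class $a$ with $\bla pt,a\bra^M_\be\ne0$. By linearity, $a$ may be taken rational.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:width}]
Apply Theorem~\ref{thm:main} to a circle subgroup with moment map $K$. For every compatible almost complex structure, each point of $M$ then lies on a nonconstant holomorphic sphere of area at most $\max K-\min K$. Given a symplectically embedded ball of radius $r$, choose a structure that is standard on it, and take the point to be its center. The monotonicity inequality gives $\pi r^2\le\max K-\min K$, as in Gromov~\cite{Gr85}.
\end{proof}

\section{Equivariant Gromov--Witten invariants}\label{s:GW}

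In this section we prove Proposition~\ref{prop:shift}. Equation \eqref{eq:int} is a form of the intertwining relation of \cite{BMO,Ir,LJ}. Since we need it for an arbitrary closed $M$, we deduce it from the associativity of the equivariant quantum product of $P$.

\subsection{The invariants of $P$}

Let $X$ be a closed Hamiltonian $S^1$-manifold with an invariant compatible almost complex structure. Pulling back classes $x_j\in H^*_{S^1}(X)$ by the evaluation maps and integrating over the equivariant virtual class gives invariants
$$
\bla x_1,\dots,x_k\bra^{X,S^1}_\be\in\R[z].
$$
We use the following properties, for which see \cite{Hi}.
\begin{enumerate}
\item[(a)] The invariants are $\R[z]$-multilinear and reduce to the ordinary ones at $z=0$. They are homogeneous of degree $\sum\deg x_j$ minus the virtual dimension, where $\deg z=2$. They vanish if no stable map in class $\be$ sends its $j$th marked point into the support of a representative of $x_j$ for every $j$.
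\item[(b)] They satisfy the Kontsevich--Manin axioms. In particular, the divisor axiom holds, and the three-point invariants define an associative and commutative deformation of the cup product on $H^{ev}_{S^1}(X)$.
\item[(c)] They satisfy the virtual localization formula: an invariant is the sum, over the components of the fixed locus of the moduli space, of the virtual integral of the restricted integrand divided by the Euler class of the virtual normal bundle.
\end{enumerate}

We apply this to $X=P$. The circle acts on $P$ by
$$
\theta\cdot(x,\zeta)_0=(x,e^{2\pi i\theta}\zeta)_0,\qquad
\theta\cdot(x,\zeta)_\infty=(\phi_{-\theta}(x),e^{2\pi i\theta}\zeta)_\infty .
$$
These formulas respect the gluing because $\ga$ is a homomorphism. The action preserves $\tau$, and its generator $Y$ satisfies $\iota_Y\tau=-d\mu$, where $\mu=-\rho K$ over $D_0$ and $\mu=-K$ over $D_\infty$. So it is Hamiltonian for $\Omega$, with moment map $\mu+h$. It preserves $J$ if we put the same $\ga$-invariant structure on all the fibers.

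Let $i_0,i_\infty$ be the inclusions of the fibers $M_0,M_\infty$ over $0$ and $\infty$. The even equivariant cohomology groups of these fibers are $V_0$ and $V_\infty$. The classes
$$
\hat\tau:=[\tau+z\mu],\qquad f:=\pi^*[\nu+z(h-1)]
$$
satisfy
\begin{equation}\label{eq:res}
i_0^*\hat\tau=[\om],\qquad i_\infty^*\hat\tau=\hat\om,\qquad i_0^*f=-z,\qquad i_\infty^*f=0 .
\end{equation}
The complement of $M_\infty$ retracts equivariantly onto $M_0$. Moreover $i_{\infty*}$ is injective in all degrees, since $i_\infty^*i_{\infty*}$ is multiplication by $\pm z$. The long exact sequence of the pair $(P,P\smallsetminus M_\infty)$ therefore gives a short exact sequence
\begin{equation}\label{eq:ses}
0\longrightarrow V_\infty\stackrel{i_{\infty*}}{\longrightarrow}H^{ev}_{S^1}(P)\stackrel{i_0^*}{\longrightarrow}V_0\longrightarrow0 .
\end{equation}

The next lemma is the equivariant version of a standard fact about fiber classes; cf.\ \cite[Prop.~1.2(ii)]{Mc00}.

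\begin{lemma}\label{le:fib}
For $x\in H^{ev}_{S^1}(P)$, $a\in H^{ev}(M)$ and $d>0$,
$$
\sum_{\tau(\be)=d}\bla x,i_{0*}a\bra^{P,S^1}_\be=\sum_{\om(\be)=d}\bla i_0^*x,a\bra^M_\be .
$$
Here the left sum is over fiber classes, and on the right the ordinary invariants of $M$ are extended $\R[z]$-linearly.
\end{lemma}

\begin{proof}
Since $\pi$ is holomorphic, a stable map in a fiber class lies in one fiber. If it is fixed by the circle, it lies in $M_0$ or in $M_\infty$. Only the maps to $M_0$ contribute to the localization formula, because $i_{0*}a$ restricts to zero on $M_\infty$.

The circle acts trivially on $M_0$, so every stable map $u:C\to M_0$ is fixed. The bundle $u^*TP$ is the sum of $u^*TM_0$, on which the action is trivial, and the product bundle $C\times T_0S^2$, on which it has weight one. The linearized Cauchy--Riemann operator splits accordingly, and on the second summand it is the standard $\bar\p$. Hence the fixed part of an equivariant Kuranishi chart is a chart for the stable maps to $M_0$, with trivial action. As $H^1(C,\Oo_C)=0$, the virtual normal bundle is the constant line $H^0(C,\Oo_C)\otimes T_0S^2=T_0S^2$. Its Euler class cancels the first factor in $i_0^*i_{0*}a=e(T_0S^2)\,a$, and what remains is the right side.
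\end{proof}

\subsection{Construction of the shift operator}

The equivariant Poincar\'e pairing on $H^{ev}_{S^1}(P)$ is perfect. We may therefore define series $W$ and $G$ of $\R[z]$-linear endomorphisms of this module by
\begin{align*}
(Wx,y)&=(\hat\tau\cup x,y)+\sum_{\be}\tau(\be)\bla x,y\bra^{P,S^1}_\be\,T^{\tau(\be)},\\
(Gx,y)&=\sum_\si\bla x,y\bra^{P,S^1}_\si\,T^{\tau(\si)},
\end{align*}
where $\be$ runs over the nonzero fiber classes and $\si$ over the section classes. The {\bf shift operator} is
$$
\Sh:=i_0^*\circ G\circ i_{\infty*}.
$$

\begin{proof}[Proof of Proposition~\ref{prop:shift}]
The exponents of $\Sh$ are nonnegative by Lemma~\ref{le:min}, and (i) follows from (a) and \eqref{eq:S}.

\smallskip
(ii) Lemma~\ref{le:fib}, \eqref{eq:A} and \eqref{eq:res} show that $i_0^*W=A\,i_0^*$. In particular $W$ preserves the kernel of $i_0^*$. By \eqref{eq:ses} there is a unique $B$ with $Wi_{\infty*}=i_{\infty*}B$. Its exponents are nonnegative, and $B_0$ is cup product with $i_\infty^*\hat\tau=\hat\om$.

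Let $\star$ be the equivariant quantum product of $P$ in which a class $\alpha$ of degree $k$ over $S^2$ has weight $T^{\tau(\alpha)}Q^k$. Only degrees $k\ge0$ occur, and $k=f(\alpha)$. By the divisor axiom,
$$
\hat\tau\star{}=W+Q\,\p G+O(Q^2),\qquad f\star{}=f+Q\,G+O(Q^2),
$$
where $f$ on the right denotes cup product. These two operators commute. The coefficient of $Q$ in their commutator gives
$$
WG-GW=f\circ\p G-\p G\circ f .
$$
Compose with $i_0^*$ on the left and with $i_{\infty*}$ on the right. By \eqref{eq:res} we have $i_0^*\circ f=-z\,i_0^*$ and $f\circ i_{\infty*}=0$. We obtain $A\,\Sh-\Sh B=-z\,\p\Sh$, which is \eqref{eq:int}.

\smallskip
(iii) By Lemma~\ref{le:min}, only the sections $s_x$, $x\in F$, contribute to $\Sh_0$. Since $F$ is connected, they lie in a single class $\si$, and
$$
(\Sh_0[p],a)=\bla i_{\infty*}[p],\,i_{0*}a\bra^{P,S^1}_\si,\qquad a\in H^{ev}(M).
$$
The first insertion can be supported in an arbitrarily small invariant neighborhood of $(p,\infty)$. If $\deg a>0$, represent $a$ by a form that vanishes near $p$, and $i_{0*}a$ by its product with an equivariant Thom form of $0\in D_0$. No section $s_x$ meets both supports, so the invariant vanishes. Thus $\Sh_0[p]$ is a multiple of $pt$, and the coefficient is the invariant with $a=1$. The virtual dimension of the space of stable maps in class $\si$ with two marked points is
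$$
2(n+1)+2(2-m)+4-6=2n+4-2m,
$$
while the insertions have total degree $2n+4$. By (a), the coefficient is $cz^m$ for some $c\in\R$.
\end{proof}

\section{Loops with a fixed maximum}\label{s:loop}

\subsection{Constructing loops}

The germ of a neighborhood of a symplectic sphere depends only on its area and Chern number, and so need not reflect the holomorphic curves in the ambient manifold. McLean~\cite{McL} used this to show that a manifold can be uniruled locally without being so globally. We use it to find a circle action near a sphere whose moment map has its maximum and minimum on that sphere. This action need not extend to $M$, but its commutator with a compactly supported diffeomorphism does.

\begin{prop}\label{prop:con}
Let $n\ge2$. Suppose that $\be\in\pi_2(M)$ has area $\kappa:=\om(\be)>0$, and that $c_1(\be)=m_1+\dots+m_n$ for integers $m_j\ge2$. Then there are a contractible loop in $\Ham(M,\om)$, generated by some $K_t$, and points $x_+,x_-\in M$ such that
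\begin{itemize}
\item $|K_t(x)|<\kappa$ for all $t$ and all $x\ne x_\pm$;
\item $K_t=\pm\bigl(\kappa-\pi\sum m_j|\zeta_j|^2\bigr)$ in Darboux coordinates centered at $x_\pm$.
\end{itemize}
\end{prop}

\begin{proof}
{\bf Step 1:} {\it The local model.}
Consider the vectors of positive integers
$$
b:=(1,m_2-1,m_3-1,\dots,m_n-1),\qquad b':=(1,m_1-1,1,\dots,1),
$$
and put $k_j:=b_j+b_j'$ for $j\ge2$. Then $2+\sum_{j\ge2}k_j=c_1(\be)$. Let $N$ be the symplectic quotient
$$
\Bigl\{(x,y,\zeta_2,\dots,\zeta_n)\in\C^{n+1}:\ \pi\Bigl(|x|^2+|y|^2+\sum_{j\ge2}k_j|\zeta_j|^2\Bigr)=\kappa,\ (x,y)\ne0\Bigr\}\Big/S^1,
$$
where the circle acts, freely, with weights $(1,1,k_2,\dots,k_n)$. The set $C:=\{\zeta_2=\dots=\zeta_n=0\}$ is a round sphere of area $\kappa$ with normal bundle $\bigoplus\Oo(k_j)$. The function
$$
H:=\pi\Bigl(|x|^2+\sum_{j\ge2}b_j'|\zeta_j|^2\Bigr)=\kappa-\pi\Bigl(|y|^2+\sum_{j\ge2}b_j|\zeta_j|^2\Bigr)
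$$
generates a circle action $R_t$ on $N$. It rotates $C$ about the poles $p_+:=C\cap\{y=0\}$ and $p_-:=C\cap\{x=0\}$. We have $0\le H\le\kappa$, and the values $\kappa$ and $0$ are attained only at $p_+$ and $p_-$, respectively.

Near $p_+$, take representatives with $x$ real and positive, and put $\zeta_1:=y$. Then $(\zeta_1,\dots,\zeta_n)$ are Darboux coordinates in which $H=\kappa-\pi\sum b_j|\zeta_j|^2$. Near $p_-$, take $y$ real and positive, and put $\zeta_1:=x$. In these Darboux coordinates $H=\pi\sum b_j'|\zeta_j|^2$.

\medskip\noindent
{\bf Step 2:} {\it Mapping the model to $M$.}
We use Gromov's $h$-principle \cite[3.4.2(A)]{Gr86}; see also \cite[Thm~2.7]{Li}. It says that a map from a symplectic manifold to one of larger dimension is homotopic to a symplectic immersion, provided that it matches the cohomology classes of the forms and is covered by a fiberwise symplectic injection of tangent bundles. Symplectic vector bundles over $S^2$ are classified by rank and Chern number, so for $n\ge2$ such an injection exists over any map $C\to M$. Hence $\be$ is represented by a symplectic immersion $u:C\to M$. After a small perturbation and a reparametrization given by Moser's theorem, we may assume that $u^*\om$ is the area form of $C$ and that $u$ identifies only finitely many pairs of points. (If $n\ge3$, it can be taken to be an embedding.)

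Each of these pairs lies on a great circle. After composing $u$ with a rotation, we may assume that $p_\pm$ lie on none of these finitely many circles. Then $u$ is injective on every closed meridian from $p_+$ to $p_-$. The normal bundle of $u$ has Chern number $c_1(\be)-2=\sum k_j$. By the symplectic neighborhood theorem, $u$ therefore extends to a local symplectomorphism $\iota$ from a neighborhood of $C$ in $N$ to $M$.

Fix a closed meridian $\ell$. It has a connected open neighborhood $V\subset N$ such that $\iota$ is defined and injective on $R_t(V)$ for every $t$. For otherwise there would be sequences $x_k\ne y_k$ converging to points $x,y\in\ell$, and $t_k\to t$, with $\iota R_{t_k}x_k=\iota R_{t_k}y_k$. Injectivity on the meridian $R_t(\ell)$ would give $x=y$, contradicting the local injectivity of $\iota$.

\medskip\noindent
{\bf Step 3:} {\it The loop.}
Choose a compactly supported Hamiltonian isotopy of $V$ whose time one map $\psi$ interchanges $p_+$ and $p_-$ and is given near each of them, in the coordinates of Step 1, by the transposition of $\zeta_1$ and $\zeta_2$. This is possible because compactly supported Hamiltonian isotopies of a connected symplectic manifold act transitively on pairs of germs of Darboux charts with distinct centers.

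The diffeomorphism $\psi_t:=R_t\psi R_t^{-1}$ has compact support in $R_t(V)$. The family $\psi_t$ is $1$-periodic and is generated by $H-H\circ\psi_t^{-1}$, which also has compact support in $R_t(V)$. Transport the diffeomorphism and the function to $M$ by the embedding $\iota|_{R_t(V)}$, and extend them by the identity and by zero. Call the results $\bar\psi_t$ and $K_t$. They are smooth in $t$, since $(t,x)\mapsto(t,\iota R_tx)$ is an open embedding of $S^1\times V$ in $S^1\times M$. Because $\iota$ is a local symplectomorphism that does not depend on $t$, the function $K_t$ generates $\bar\psi_t$. It therefore also generates the based loop
$$
\phi_t:=\bar\psi_t\circ\bar\psi_0^{-1}.
$$
Applying the same construction along the isotopy from the identity to $\psi$ contracts this loop.

Put $x_\pm:=\iota(p_\pm)$. Since $0\le H\le\kappa$, we have $|H-H\circ\psi_t^{-1}|\le\kappa$, and equality is possible only at $p_\pm$. On a small ball about $p_+$,
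\begin{align*}
H-H\circ\psi_t^{-1}
&=\kappa-\pi\Bigl((b_1+b_2')|\zeta_1|^2+(b_2+b_1')|\zeta_2|^2+\sum_{j\ge3}(b_j+b_j')|\zeta_j|^2\Bigr)\\
&=\kappa-\pi\sum m_j|\zeta_j|^2 .
\end{align*}
Near $p_-$ we get the negative of this expression, with $\zeta_1$ and $\zeta_2$ interchanged.
\end{proof}

\subsection{The existence criterion}

For the converse we need to know that a fixed maximum cannot be too degenerate. The following lemma is essentially due to Chance~\cite{Ch}; we include a short proof. The notation is that of \S\ref{ss:S}.

\begin{lemma}\label{le:neg}
If $\ga$ is a nonconstant loop with a fixed maximum, then $c_1^\Ver(s_x)<0$ for some $x\in F$.
\end{lemma}

\begin{proof}
The set $F$ is closed, nonempty and different from $M$, so it has a boundary point $x$. Let $Q_t\le0$ be the Hessian of $K_t$ at $x$.

Suppose that $Q_t=0$ for all $t$. Then $d\phi_t(x)$ is the identity, and we may choose $J$ so that its vertical part is constant along $s_x$. The linearized equation for holomorphic sections at $s_x$ is then the standard $\bar\p$ operator on $S^2\times T_xM$. It is surjective, and its kernel consists of the constants. By the implicit function theorem, there is a holomorphic section homologous to $s_x$ through $(x',0)$ for every $x'$ near $x$. Lemma~\ref{le:min} implies that $x'\in F$, contrary to the choice of $x$.

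Hence there are a time $t_0$ and a Lagrangian subspace $L\subset T_xM$ such that $Q_{t_0}$ is nonzero on $L_{t_0}$, where $L_t:=d\phi_t(x)L$. Identify $T_xM$ with $\C^n$. The derivative of $\arg\det^2(L_t)$ is $2\tr(Q_t|_{L_t})$, which is nonpositive everywhere and negative at $t_0$. So the Maslov index of the loop $L_t$, which equals $2c_1^\Ver(s_x)$, is negative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loop}]
Clearly (ii) implies (i).

Assume (iii). Replacing $\be$ by a multiple, we may suppose that $k:=c_1(\be)-2(n-2)\ge7$. Then $\Z/k$ has more than two units, so $k=m_1+m_2$ with $m_1,m_2\ge2$ relatively prime. Proposition~\ref{prop:con}, with $m_j=2$ for $j\ge3$, gives (ii).

Assume (i). Suppose first that $\bla pt,a,b\bra^M_\be\ne0$ for some $\be\ne0$ and homogeneous $a,b$. Then $\be$ is spherical and has positive area. The classes $a$ and $b$ have positive degree by the fundamental class axiom, so $2c_1(\be)=\deg a+\deg b>0$. Thus (iii) holds.

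If there is no such invariant, then $a\mapsto(a,pt)$ is a ring homomorphism from quantum cohomology to $\La_\R$; cf.\ \cite[Lemma~2.1]{Mc09}. It cannot vanish on the unit $\Ss(\ga)$. Hence $\bla i_*pt\bra^P_\si\ne0$ for some section class $\si$, and the dimension formula gives $c_1^\Ver(\si)=0$. There is a stable map in class $\si$ through every point of $P$, in particular through a point that lies on no section $s_x$. So $\tau(\si)>0$ by Lemma~\ref{le:min}. Now take $x$ as in Lemma~\ref{le:neg}. The class $\si-[s_x]$ is spherical and has degree zero over $S^2$, and so is the image of some $\be\in\pi_2(M)$. Then $\om(\be)=\tau(\si)>0$ and $c_1(\be)=-c_1^\Ver(s_x)>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ex}(i)]
Every rational curve in the blow up lies in the exceptional divisor. So no nonconstant genus zero stable map passes through a general point, and the manifold is not uniruled. A line in the exceptional divisor has positive area and Chern number $n-1>0$, so Theorem~\ref{thm:loop} applies.
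\end{proof}

One can obtain an example without the $h$-principle. When $n=4$, take the sphere in Step 2 of Proposition~\ref{prop:con} to be a twisted cubic in the exceptional divisor $\PP^3$. Its Chern number is $9=3+2+2+2$.

\begin{rmk}\label{rmk:gap}
The difficulty in \cite{Mc09} appears to lie in Lemma~3.11(i) of that paper. It asserts that certain relative invariants of a local model $(W,D^+)$, with insertion $\tau_1pt$, vanish in the classes $s_W+d\lambda$. The dimension count given there excludes $d\ge1$, but not $d=0$. For $d=0$ the sections through a point form a family of complex dimension one, which is the right dimension for this insertion. The corresponding term is absent from \cite[Cor.~3.12]{Mc09}, and by \cite[Rmk~2.16(i)]{Mc09} that corollary is applied in exactly the class of $s_W$. None of our results depends on this diagnosis.
\end{rmk}

\subsection{Length minimizing loops}

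The Hofer length of a loop is $\int_0^1(\max K_t-\min K_t)\,dt$. It equals $L^+(\ga)+L^+(\ga^{-1})$, where $\ga^{-1}=\{\phi_{-t}\}$,
$$
L^+(\ga):=\int_0^1\bigl(\max K_t-\overline{K_t}\bigr)\,dt,
$$
and $\overline{K_t}$ is the mean value of $K_t$. We shall blow up a loop from Proposition~\ref{prop:con} until it is semifree near its extrema. That such a loop is length minimizing follows from a well known argument; cf.\ \cite{MT} and \cite[Ch.~9]{MS}.

\begin{proof}[Proof of Corollary~\ref{cor:ex}(ii)]
Apply Proposition~\ref{prop:con} to the one point blow up of $T^4$, with $\be$ equal to five times the exceptional class and $(m_1,m_2)=(2,3)$. The loop is linear near $x_+$, and so lifts to the blow up along a small ball centered there. In the action coordinates $\mu_j=\pi|\zeta_j|^2$ we have $K_t=\kappa-2\mu_1-3\mu_2$, and blowing up cuts off the corner $\mu_1+\mu_2<\delta$. At the new vertex $(\delta,0)$ there are action coordinates $\mu_1'=\mu_1+\mu_2-\delta$, $\mu_2'=\mu_2$, in which $K_t=\kappa-2\delta-2\mu_1'-\mu_2'$. Blow up again by cutting off $\mu_1'+\mu_2'<\delta'$, where $0<\delta'<\delta$. In the coordinates $\mu_1''=\mu_1'$, $\mu_2''=\mu_1'+\mu_2'-\delta'$ we then have
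$$
K_t=\kappa-2\delta-\delta'-\mu_1''-\mu_2'' .
$$
If $\delta$ is small, the point $\mu''=0$ is a strict fixed maximum of the lifted loop, and both weights there are $-1$. Do the same at $x_-$.

Let $M$ be the product of the resulting $4$-manifold with $T^{2n-4}$, and let $\ga$ be the product of the lifted loop with the identity. The manifold $M$ is deformation equivalent to the product of a complex torus with a five point K\"ahler blow up of a complex $2$-torus. Hence it is not uniruled.

Normalize the Hamiltonian of $\ga$ by $\max K_t=0$, so that $F$ is a copy of $T^{2n-4}$, and choose $J$ to be standard near $F$ on each fiber. By Lemma~\ref{le:min}, the only stable maps in the class $\si:=[s_x]$ are the sections $s_x$, $x\in F$. Their normal bundles are $\Oo(-1)^2\oplus\Oo^{n-2}$, so they are regular. Thus $\bla i_*a\bra^P_\si=\int_Fa$, which is nonzero for $a=[\om]^{n-2}$.

Now let $\ga'$ be a loop homotopic to $\ga$. Choose a smooth generating Hamiltonian with $-\varepsilon\le\max K_t'\le0$, and form $P',\tau',\Omega'$ as in \S\ref{ss:S}. The homotopy identifies $P'$ with $P$ in such a way that $\Omega'$ is a deformation of $\Omega$. Hence $\si$ has a holomorphic representative in $P'$, and Lemma~\ref{le:min} gives $\tau'(\si)\ge0=\tau(\si)$. The classes $[\tau]$ and $[\tau']$ agree on the fiber, so $[\tau']=[\tau]+\lambda\,\pi^*[\nu]$ with $\lambda\ge0$. Therefore $\int(\tau')^{n+1}\ge\int\tau^{n+1}$. On the other hand,
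$$
\int_P\tau^{n+1}=-(n+1)\int_0^1\!\!\int_MK_t\,\om^n\,dt,
$$
and likewise for $\tau'$. It follows that $L^+(\ga')+\varepsilon\ge L^+(\ga)$ for every $\varepsilon>0$. The same argument applies to the inverse loops, so $\ga'$ is at least as long as $\ga$. Since $\ga$ has positive length, it is not contractible.
\end{proof}

\begin{thebibliography}{BSWX}
\bibitem[McL]{McL} M. McLean, Local uniruledness does not imply global uniruledness in symplectic topology, note on the author's web page.
\end{thebibliography}

\end{document}
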